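\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.9cm,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exam}{Example}[section]
\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Super-approximation over Finitely Generated Rings\\ and Uniform Counting in Bruhat--Tits Trees}
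\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a commutative ring of any dimension, $\G$ a simply connected Chevalley group and $\Gamma<\G(A)$ a finitely generated group. Suppose that $\Gamma$ contains a Zariski dense subgroup of $\G(\Z)$. We prove that, once finitely many primes are inverted, the quotients of $\Gamma$ modulo all ideals of finite index are expanders. In characteristic $p$ it is enough that $\Gamma$ contains one elementary unipotent and acts irreducibly on the Lie algebra modulo each maximal ideal. This proves the super-approximation conjecture over finitely generated rings for these groups, and extends Selberg's theorem to $\SL_2$ over every finitely generated $\Z[1/6]$-algebra. We deduce exponential mixing and effective counting, uniform over all congruence covers, for discrete groups with a unipotent element acting on a Bruhat--Tits tree. These groups need not lie in an arithmetic group.
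\end{abstract}

\section{Introduction}

Let $\Gamma$ be a discrete group acting on a locally finite tree $\T$. A basic problem is to count, with an error term, the points of a $\Gamma$-orbit at a given distance from a vertex. Kwon \cite{Kw} treated it for groups of infinite covolume. His method is exponential mixing of the geodesic translation map, under a hypothesis called the \emph{weighted spectral gap} (WSG) property; see also \cite{BPP}. Sieve methods ask for more. One has to count in a congruence class, with a rate that does not depend on the modulus. For hyperbolic manifolds such results are proved in \cite{BGS,MO,OW,Sa}, and they rest on the following property.

For a finite group $H$ generated by a family $S$, put
$$\gap(H,S)=\min_{\pi,v}\ \frac1{2|S|}\sum_{s\in S}\|\pi(s)v-v\|^2,$$
where $\pi$ runs over the nontrivial irreducible unitary representations and $v$ over unit vectors. This is the first nonzero eigenvalue of the normalized Laplacian of the Cayley graph.

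\begin{defn}
Let $A$ be a commutative ring and let $\Gamma<\mathrm{GL}_n(A)$ be generated by a finite set $S$. Write $\Gamma(\fa)$ for the kernel of reduction modulo an ideal $\fa$. We say that $\Gamma$ has \emph{super-approximation} if $\gap(\Gamma/\Gamma(\fa),S)$ is bounded away from $0$ as $\fa$ runs over all ideals of finite index.
\end{defn}

For $\SL_2(\Z)$ this follows from Selberg's theorem \cite{Se}. For thin groups over $\Z$ it was developed from the work of Bourgain and Gamburd \cite{BG} in \cite{SV,BV,HS}. Over $\F_p[t]$, Bradford \cite{Bra} and Longo and Salehi Golsefidy \cite{LS} obtained it for certain square-free moduli.

Lubotzky conjectured that the same phenomenon occurs over every finitely generated ring \cite[Conjecture 2.25]{Lu2}. In the corrected form of \cite[\S1.2]{LS}, the conjecture says that over a finitely generated domain, $\Gamma$ has super-approximation as soon as all open subgroups of its congruence completion have finite abelianization. In dimension greater than one it is known for the full elementary groups of rank at least two \cite{KN}, which even have property (T) \cite{EJ,EJK}. As far as we know, it has been open for thin groups, and in rank one even for groups that surject onto every $\SL_2(A/\fa)$. The Bourgain--Gamburd method starts from logarithmic girth, and in higher dimension the girth can be much smaller for every generating set (Example \ref{ex:girth}).

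We prove the conjecture in all dimensions for a large class of groups. Let $\G$ be a simply connected Chevalley group scheme with irreducible root system and Lie algebra $\g$. Let $\alpha$ be the highest root, $x_{\pm\alpha}$ the root subgroups and $X\in\g$ the root vector of $\alpha$. Put $N=6h^\vee$, where $h^\vee$ is the dual Coxeter number. For $\SL_n$ we have $N=6n$, and $x_\alpha(1)$ is an elementary matrix. In $\SL_2$ we write
$$u^+(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad u^-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$

\begin{defn}
A subgroup $\Gamma<\G(A)$ is \emph{spanning} if $\Ad(\Gamma)X$ spans $\g(A/\fm)$ for every maximal ideal $\fm$ of finite index.
\end{defn}

If $A$ is a domain containing $1/N$ and $\Gamma$ is Zariski dense, this holds after inverting one element of $A$. Here is our main theorem.

\begin{thm}\label{main}
Let $A$ be a commutative ring containing $1/N$, and let $\Gamma<\G(A)$ be generated by a finite set $S$. Assume one of the following.
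\begin{enumerate}[(a)]
\item $S$ contains the image of a finite set $S_0\subset\G(\Z)$ that generates a Zariski dense subgroup, and $A$ contains $1/N_0$. Here $N_0$ is an integer depending only on $S_0$, given by Theorem \ref{seed}.
\item $S$ contains $x_\alpha(1)$ and $x_{-\alpha}(1)$, and $\Gamma$ is spanning.
\item $A$ has prime characteristic $p$, $S$ contains $x_\alpha(1)$, and $\Gamma$ is spanning.
\end{enumerate}
Then there is $\varepsilon>0$ such that
$$\gap(\Gamma/\Gamma(\fa),S)\ge\varepsilon\quad\text{for every ideal $\fa$ of finite index in $A$.}$$
The constant $\varepsilon$ depends only on $\G$ and $|S|$, together with $S_0$ in case (a) and $p$ in case (c).
\end{thm}

In particular $\varepsilon$ depends neither on the ring nor on the remaining generators. In case (a) these generators are arbitrary, and their entries may be transcendental. We single out two special cases.

\begin{coro}\label{selberg}
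\begin{enumerate}[(1)]
\item For each $d$ there is $\varepsilon_d>0$ with the following property. If a finite commutative ring $R$ of order prime to $6$ is generated by $y_1,\dots,y_d$, then $u^+(1),u^-(1),u^-(y_1),\dots,u^-(y_d)$ generate $\SL_2(R)$ with gap at least $\varepsilon_d$.
\item Fix $r$ and a prime $p\nmid N$. The Cayley graphs of the groups $\G(\F_{p^n})$, $n\ge1$, with respect to \emph{all} generating sets of size at most $r$ that contain $x_\alpha(1)$, form a family of expanders.
\end{enumerate}
\end{coro}

Part (1) is Selberg's theorem, in its expander form, for $\Z[1/6][y_1,\dots,y_d]$. Part (2) is a case of the conjecture that all Cayley graphs of finite simple groups of bounded rank are uniform expanders \cite{Bre}. That conjecture is known over prime fields outside a sparse set of primes \cite{BrG,BB}, whereas here the characteristic is fixed.

For groups generated by quadratic unipotents we obtain an explicit bound. It does not depend on the size of the matrices and needs no irreducibility.

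\begin{thm}\label{quadratic}
Let $r\ge2$ and let $p>4(r-1)^2$ be prime. Let $g_1,\dots,g_r$ be elements of a finite $\F_p$-algebra, not necessarily commutative, with $(g_i-1)^2=0$. Then
$$\gap\bigl(\langle g_1,\dots,g_r\rangle,\{g_1,\dots,g_r\}\bigr)\ge\frac{2}{rp^2}\Bigl(1-\frac{2(r-1)}{\sqrt p}\Bigr).$$
\end{thm}

We return to the counting problem. Let $\F$ be a local field of characteristic $p\ge5$, let $\T$ be the Bruhat--Tits tree of $\SL_2(\F)$, and let $\phi$ be the geodesic translation on the space $S\T$ of geodesics. Let $\Gamma<\SL_2(\F)$ be a non-elementary discrete group containing a nontrivial unipotent element, as every group with a cusp does. After conjugation, $u^+(1)\in\Gamma$. Let $A\subset\F$ be a ring containing the entries of $\Gamma$, in which the lower left entries generate the unit ideal. Let $\widetilde F$ be a potential for $\Gamma$, with critical exponent $\delta$ and Gibbs measure $m$. We assume:
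\begin{enumerate}[(i)]
\item some finitely generated subgroup of $\Gamma$ surjects onto $\Gamma/\Gamma(\fa)$ for all $\fa$ of finite index;
\item $m$ is finite on $\Gamma\backslash S\T$, and $(\Gamma,\widetilde F)$ has the WSG property.
\end{enumerate}
Both conditions hold automatically if $\Gamma$ is finitely generated. Example \ref{ex:cusp} gives groups with a cusp that satisfy them.

Let $\Gamma_\fa$ be the group generated by $\Gamma(\fa)$ and the squares in $\Gamma$. By (i) there are only finitely many groups $\Gamma_\fa$. If $\Gamma$ surjects onto $\SL_2(A/\fa)$, then $\Gamma_\fa=\Gamma$.

\begin{thm}\label{tree}
There is $\theta<1$ such that the following hold for every ideal $\fa$ of finite index.
\begin{enumerate}[(1)]
\item Let $s\ge1$ and let $V_0$ be a finite set of vertices. Let $f_1,f_2$ be $\Gamma(\fa)$-invariant functions of $\xi\in S\T$ that depend only on $\xi|_{[-s,s]}$ and vanish unless $\xi(0)\in\Gamma V_0$. If the average of $f_1$ over $\Gamma_\fa/\Gamma(\fa)$ is zero, then for $n\ge0$
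$$\Bigl|\int_{\Gamma(\fa)\backslash S\T}(f_1\circ\phi^{n})\,\overline{f_2}\,dm\Bigr|\le C\theta^n\|f_1\|_2\|f_2\|_2 .$$
The constant $C$ depends on $s$ and $V_0$, but not on $\fa$, $f_1$ or $f_2$.
\item For a vertex $x$ of the minimal $\Gamma$-invariant subtree and $g\in\Gamma$,
$$\sum_{\gamma\in g\Gamma(\fa),\ d(x,\gamma x)=n}e^{\int_x^{\gamma x}\widetilde F}=\frac{c(n)\,e^{\delta n}}{[\Gamma:\Gamma(\fa)]}+O(\theta^ne^{\delta n}).$$
The function $c$ is periodic, has positive mean, and depends only on $x$ and the coset $g\Gamma_\fa$. The implied constant does not depend on $\fa$ or $g$.
\end{enumerate}
\end{thm}

The main step is a Ramanujan bound over an arbitrary finite commutative ring $B$ (Theorem \ref{angle}). It bounds the angle between the vectors fixed by $u^+(B)$ and those fixed by $u^-(tB)$ in a congruence representation. As a result, a vector that is almost fixed by $x_\alpha(B)$ and by an element $\gamma$ is almost fixed by $x_\alpha(B[c])$, where $c$ is a matrix coefficient of $\gamma$. The loss does not depend on $B$, so we can adjoin the variables one at a time.

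Several ideas are borrowed. Lubotzky \cite{Lu1} used Ramanujan graphs over a varying field of constants to find expanding generators of $\SL_2(\F_{p^n})$; see \cite{LSh} for recent work on powers of simple groups. The passage to a finite part of a Ramanujan diagram is due to Morgenstern \cite{Mo1,Mo2}. Our treatment of nilpotent ideals adapts the spectral measure argument of Burger \cite{Bu} and Shalom \cite{Sh}, and Shalom also adjoins variables one at a time. Enlarging the field of a root subgroup by means of a second transvection goes back to Dickson, and is used for diameter bounds in \cite{GHS}. Theorem \ref{quadratic} uses the angle criterion of \cite{DJ,EJ}.

We do not prove the whole conjecture. The method needs a subgroup from which to start, and it says nothing about the group generated by two generic matrices.

Section 2 fixes notation and states the results that we quote. Section 3 proves the Ramanujan bound. Section 4 proves Theorems \ref{main} and \ref{quadratic} and gives examples. Section 5 proves Theorem \ref{tree}.

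\section{Notation and preliminaries}

Rings have a unit, which their subrings contain. They are commutative unless we say otherwise. Representations are unitary and finite dimensional.

\subsection{Almost invariant vectors}
For a representation $\pi$ of a group, a vector $v$ and a subset $Y$ of the group, put
$$\|Y\|_v=\sup_{g\in Y}\|\pi(g)v-v\|.$$
Then $\|YY'\|_v\le\|Y\|_v+\|Y'\|_v$ and $\|Y^{-1}\|_v=\|Y\|_v$. Let $H$ be a finite group generated by $S$, and let $P_H$ be the orthogonal projection onto its fixed vectors. Then
\begin{equation}\label{basic}
\|v-P_Hv\|\le\|H\|_v\le2\|v-P_Hv\|,\qquad 2\gap(H,S)\,\|v-P_Hv\|^2\le\|S\|_v^2 .
\end{equation}
If $\pi$ is irreducible and $\|v\|=1$, Schur's lemma shows that $w=v\otimes\bar v$ in $\pi\otimes\bar\pi$ satisfies
\begin{equation}\label{tensor}
\|w-P_Hw\|^2=1-1/\dim\pi .
\end{equation}

\subsection{Chevalley groups}
We refer to \cite{St,SS}. Let $D$ be the rank of $\g$ as a $\Z$-module. The Killing form is perfect over $\Z[1/N]$. We divide it by $2h^\vee$ to obtain an invariant form $(\cdot,\cdot)$ that pairs the root vectors of $\alpha$ and $-\alpha$ to $1$. For $p\nmid N$, the group $\G(\F_p)$ acts absolutely irreducibly on $\g(\F_p)$. The kernel of $\Ad$ is the centre of $\G$, which is killed by an integer $z_\G$.

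For a $\Z[1/N]$-algebra $R$ and $\gamma\in\G(R)$, we write
$$X_\gamma=\Ad(\gamma)X,\qquad x_\gamma(b)=\gamma x_\alpha(b)\gamma^{-1},\qquad c(\gamma)=(X,X_\gamma).$$
Since $\alpha$ is a long root,
\begin{equation}\label{exp}
\Ad x_\gamma(b)=1+b\ad X_\gamma+\tfrac12b^2(\ad X_\gamma)^2 .
\end{equation}
For $\SL_2$, the element $-c(\gamma)$ is the square of the lower left entry of $\gamma$.

\begin{thm}\label{seed}
Let a finite set $S_0\subset\G(\Z)$ generate a Zariski dense subgroup. There are $N_0\ge1$ and $\varepsilon_0>0$ such that, for every $n$ prime to $N_0$, the set $S_0$ generates $\G(\Z/n)$ with gap at least $\varepsilon_0$. For $S_0=\{u^+(1),u^-(1)\}\subset\SL_2(\Z)$ one can take $N_0=1$.
\end{thm}

Generation is strong approximation \cite{MVW}. The gap is due to Bourgain and Varj\'u \cite{BV} for $\SL_n$ and to He and de Saxc\'e \cite{HS} for all simple groups. The last sentence follows from Selberg's theorem.

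\subsection{Congruence quotients of the Bruhat--Tits tree}
Let $k$ be a field with $q$ elements and let $\T_k$ be the $(q+1)$-regular tree of $\SL_2(k((1/t)))$. For a discrete subgroup $\Delta$, give the orbit of a vertex $x$ the weight $1/|\Delta_x|$. The adjacency operator $\mathcal A$ is self-adjoint on $\ell^2(\Delta\backslash V\T_k)$.

\begin{thm}[Drinfeld \cite{Dr}; see \cite{Mo1}]\label{drinfeld}
Let $\Delta$ be a principal congruence subgroup of $\SL_2(k[t])$. Then $\|\mathcal A\|\le2\sqrt q$ on the orthogonal complement of the functions that are constant on each of the two types of vertices.
\end{thm}

This is the usual translation of the Ramanujan conjecture for $\mathrm{GL}_2$ over function fields. The continuous spectrum is tempered, and the residual spectrum consists of the excluded functions.

\subsection{Gibbs measures and the WSG property}\label{gibbs}
We follow \cite[\S\S2--4]{Kw} and \cite{BPP}. Let $\Gamma$ act properly, non-elementarily and without inversions on a locally finite tree $\T$. A \emph{potential} $\widetilde F$ is a $\Gamma$-invariant real function on oriented edges, and $\int_x^y\widetilde F$ is its sum along the segment from $x$ to $y$.

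Let $\mathcal E$ be the set of oriented edges of the minimal invariant subtree. For $e\in\mathcal E$, let $h(e)>0$ be the mass of the set of ends ahead of $e$, for the Patterson measure based at the terminal vertex of $e$. If $e'\in\mathcal E$ follows $e$ without backtracking, put
\begin{equation}\label{chain}
\mathsf p(e,e')=e^{\widetilde F(e')-\delta}\,h(e')/h(e),
\end{equation}
and put $\mathsf p(e,e')=0$ otherwise. This is a $\Gamma$-invariant Markov kernel. The Gibbs measure $m$ on $S\T$ is a $\Gamma$-invariant stationary Markov measure with this kernel. We also write $m$ for the measures that it induces on quotients.

Write $e\to e'$ if a non-backtracking path of at least one step leads from $e$ to $e'$. For any $e,e'\in\mathcal E$ there is $\gamma\in\Gamma$ with $e\to\gamma e'$. Indeed, one can take a high power of a hyperbolic element whose attracting point is ahead of $e$ and whose repelling point is behind $e'$. Thus the quotient chain $\bar{\mathsf p}$ on $\Gamma\backslash\mathcal E$ is irreducible.

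The pair $(\Gamma,\widetilde F)$ has the \emph{WSG property} if there are a positive function $\tau$ on $\Gamma\backslash\mathcal E$ and $\rho<1$ such that $\bar{\mathsf p}\tau\le\rho\tau$ outside a finite set. The return time to that set then has an exponential tail. By irreducibility, so does the return time to any single state \cite[\S4.1]{Kw}. This is the only consequence that we use, and we do not need $\Gamma$ to be full in the sense of \cite{Kw}.

\section{A Ramanujan bound over finite rings}

Let $B$ be a finite ring. Put
$$\Lambda(B)=\{g\in\SL_2(B[t]): g(0)\in u^+(B)\},\qquad U^+=u^+(B),\qquad U^-=u^-(tB).$$
We call a homomorphism defined on $\Lambda(B)$ \emph{congruence} if, for some monic $f\in B[t]$, it kills all $g\equiv1\bmod f$. We may always take $f$ divisible by $t$. In a representation of $\Lambda(B)$, let $P_\pm$ be the projection onto the vectors fixed by $U^\pm$.

\begin{thm}\label{angle}
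Let $q$ be the least cardinality of a residue field of $B$. In every nontrivial irreducible congruence representation of $\Lambda(B)$,
$$\|P_+P_-\|\le 2/\sqrt q .$$
\end{thm}

We begin with generators of $\Lambda(B)$. For an ideal $J$ of $B$, let $\Lambda_J$ be the kernel of $\Lambda(B)\to\Lambda(B/J)$.

\begin{lem}\label{gen}
The group $\Lambda(B)$ is generated by $u^+(B[t])$ and $u^-(tB[t])$. Hence it surjects onto every $\Lambda(B/J)$. If $B$ is local with maximal ideal $\fm$, a congruence representation that kills $\Lambda_\fm$ defines a congruence representation of $\Lambda(B/\fm)$.
\end{lem}

\begin{proof}
We may assume that $B$ is local. First let $B$ be a field, and let $(a,c)$ be the first column of $g$. Then $a(0)=1$ and $c(0)=0$. If $\deg c>\deg a$, we lower $\deg c$ by a left multiplication from $u^-(tB[t])$. If $c\ne0$ and $\deg c\le\deg a$, we lower $\deg a$ using $u^+(B[t])$. The process ends with $(a,c)=(1,0)$, that is, in $u^+(B[t])$.

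For general $B$ it remains to treat $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Lambda_\fm$. Here $a=1+ty$ with $y\in\fm[t]$, so $a$ is a unit and
$$g=u^-(c/a)\operatorname{diag}(a,a^{-1})\,u^+(b/a).$$
The same factorization of $u^+(y)u^-(t)$ has the same diagonal factor. This proves generation.

For the last claim, let $f$ be monic and divisible by $t$, and let $g\in\Lambda(B)$ be congruent to $1$ modulo $(\fm,f)$. Choose $a'\in1+\fm[t]$ and $b',c'\in\fm[t]$ congruent modulo $f$ to the corresponding entries of $g$, and put $d'=(1+b'c')/a'$. These entries define an element of $\Lambda_\fm$ congruent to $g$ modulo $f$. So a representation of level $f$ that kills $\Lambda_\fm$ also kills $g$.
\end{proof}

\subsection{Fields}

\begin{lem}\label{field}
Theorem \ref{angle} holds when $B=k$ is a field.
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda(k)$, and let $(\pi,V)$ be the representation. It kills a principal congruence subgroup $\Delta\subset\Lambda$. Consider the $\Lambda$-equivariant maps $\psi\colon V\T_k\to V$, with
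$$\|\psi\|^2=\sum_{x\in\Lambda\backslash V\T_k}\|\psi(x)\|^2/|\Lambda_x| .$$
Up to a scaling of the norm they form a subspace of $\ell^2(\Delta\backslash V\T_k)\otimes V$. The projection of $\psi$ onto the maps that are constant on each type is again equivariant. It vanishes, because $\Lambda$ preserves types and $V$ has no fixed vector. By Theorem \ref{drinfeld}, $|\langle\mathcal A\psi,\psi\rangle|\le2\sqrt q\,\|\psi\|^2$.

Let $O=k[[1/t]]$ and let $x_j$ be the class of the lattice $O\oplus t^jO$. The stabilizers in $\Lambda$ of the consecutive vertices $x_{-1},x_0,x_1,x_2$ are
$$u^+(k+tk),\qquad U^+,\qquad U^-,\qquad u^-(tk+t^2k).$$
So the neighbours of $x_0$ are $x_{-1}$ and the $q$ vertices of $U^+x_1$, and the neighbours of $x_1$ are $x_2$ and the $q$ vertices of $U^-x_0$. The orbits $\Lambda x_0$ and $\Lambda x_1$ have different types. Neither contains $x_{-1}$ or $x_2$, whose stabilizers are larger.

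Let $v_\pm$ be unit vectors fixed by $U^\pm$. Define $\psi(gx_0)=\pi(g)v_+$ and $\psi(gx_1)=\pi(g)v_-$ for $g\in\Lambda$, and put $\psi=0$ elsewhere. Then $\mathcal A\psi(x_0)=qP_+v_-$ and $\mathcal A\psi(x_1)=qP_-v_+$. Therefore
$$\|\psi\|^2=2/q,\qquad\langle\mathcal A\psi,\psi\rangle=2\operatorname{Re}\langle v_+,v_-\rangle .$$
Multiplying $v_+$ by a suitable scalar gives $|\langle v_+,v_-\rangle|\le2/\sqrt q$.
\end{proof}

\subsection{Nilpotent ideals}

\begin{lem}\label{nil}
Let $B$ be local with residue field $k=B/\fm$ of order $q$. In an irreducible representation of $\Lambda(B)$ that does not kill $\Lambda_\fm$, we have $\|P_+P_-\|\le2/\sqrt q$.
\end{lem}

\begin{proof}
Take a chain of ideals from $0$ to $\fm$ with simple quotients. Divide $B$ by the last ideal $J$ of the chain for which $\Lambda_J$ acts trivially. We may thus assume that $\Lambda_{jB}$ acts nontrivially for some nonzero $j\in\fm$ with $j\fm=0$. This subgroup is normal, so it has no fixed vector.

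Let $\mathsf e,\mathsf h,\mathsf f$ be the standard basis of $\mathfrak{sl}_2(k)$. We have $\Lambda_{jB}=1+j\fu$, where
$$\fu=k[t]\mathsf e\oplus tk[t]\mathsf h\oplus tk[t]\mathsf f ,$$
and $\Lambda(B)$ acts on $\fu$ through the adjoint action of $\Lambda(k)$. A nontrivial additive character of $k$ identifies the characters of $\fu$ with the $k$-linear forms $\lambda$ on $\fu$. Only nonzero forms occur in our representation.

We decompose $\fu=\bigoplus_{n\ge0}W_n^+=\bigoplus_{n\ge0}W_n^-$, where $W_0^+=k\mathsf e$, $W_0^-=kt\mathsf f$, and for $n\ge1$
$$W_n^+=\langle t^n\mathsf f,\ t^n\mathsf h,\ t^n\mathsf e\rangle,\qquad W_n^-=\langle t^{n-1}\mathsf e,\ t^n\mathsf h,\ t^{n+1}\mathsf f\rangle .$$
The spaces $W_n^\pm$ are $U^\pm$-invariant. Conjugation by $\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$ exchanges the two signs. For $\lambda\neq0$, let $n_\pm(\lambda)$ be the least $n$ with $\lambda|_{W_n^\pm}\ne0$. Put $\omega(\lambda)=1$, $\frac12$ or $0$ according as $n_+(\lambda)$ is smaller than, equal to or larger than $n_-(\lambda)$.

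We claim that if $n=n_+(\lambda)\ge1$, then the forms $\lambda_b=\lambda\circ\Ad u^+(b)$ satisfy
\begin{equation}\label{roots}
\sum_{b\in k}\omega(\lambda_b)\le1 .
\end{equation}
All of them have $n_+(\lambda_b)=n$. The polynomial
$$w(b)=\lambda_b(t^n\mathsf f)=\lambda(t^n\mathsf f)+b\lambda(t^n\mathsf h)-b^2\lambda(t^n\mathsf e)$$
is nonzero, and its derivative is $\lambda_b(t^n\mathsf h)$. Since $t^n\mathsf f\in W_{n-1}^-$, the condition $\omega(\lambda_b)>0$ forces $b$ to be a root of $w$. Since $t^n\mathsf h\in W_n^-$, the condition $\omega(\lambda_b)=1$ forces a double root. There are at most two roots, counted with multiplicity, and \eqref{roots} follows.

Let $v_\pm$ be unit vectors fixed by $U^\pm$, and let $a_\pm(\lambda)$ be the norm of the $\lambda$-component of $v_\pm$. The function $a_+$ is invariant under $\lambda\mapsto\lambda_b$. It vanishes where $n_+=0$, because $v_+$ is fixed by $u^+(jB)=1+jW_0^+$. Averaging over $b$ and using \eqref{roots}, we get $\sum\omega a_+^2\le1/q$. By symmetry $\sum(1-\omega)a_-^2\le1/q$. The Cauchy--Schwarz inequality now gives
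$$|\langle v_+,v_-\rangle|\le\sum\omega a_+a_-+\sum(1-\omega)a_+a_-\le\Bigl(\sum\omega a_+^2\Bigr)^{1/2}+\Bigl(\sum(1-\omega)a_-^2\Bigr)^{1/2}\le\frac2{\sqrt q}.\qedhere$$
\end{proof}

\subsection{Arbitrary finite rings}

\begin{proof}[Proof of Theorem \ref{angle}]
For local $B$, combine Lemmas \ref{gen}, \ref{field} and \ref{nil}. In general $B=\prod B_i$ with $B_i$ local, and $\Lambda(B)=\prod\Lambda(B_i)$. The representation is a tensor product of irreducible congruence representations, and $P_+P_-$ is the tensor product of the corresponding operators. All of these have norm at most $1$. Each nontrivial factor contributes a norm at most $2/\sqrt q$.
\end{proof}

\begin{coro}\label{nine}
Suppose that $1/6\in B$. Every vector $v$ in a congruence representation satisfies
$$\|\Lambda(B)\|_v\le9\max(\|U^+\|_v,\|U^-\|_v).$$
The image of any congruence homomorphism is generated by the images of $U^+$ and $U^-$.
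\end{coro}

\begin{proof}
Let $P$ be the projection onto the fixed vectors of $\Lambda(B)$. On the kernel of $P$ we have $\|P_++P_-\|\le1+\|P_+P_-\|\le1+2/\sqrt5<1.9$. Hence
$$\tfrac1{10}\|v-Pv\|^2\le\|v-P_+v\|^2+\|v-P_-v\|^2 .$$
The first claim follows from \eqref{basic}, as $2\sqrt{20}<9$. For the second, apply the first to the permutation representation on the cosets of the subgroup generated by the two images.
\end{proof}

\section{Uniform spectral gap}

Theorem \ref{main} will follow from the next statement.

\begin{thm}\label{finite}
For each $r$ there is $\kappa=\kappa(\G,r)>0$ with the following property. Let $R$ be a finite ring containing $1/N$, let $U<\G(R)$ be the cyclic group generated by $x_\alpha(1)$, and let $S\subset\G(R)$ have at most $r$ elements. If $H=\langle U,S\rangle$ is spanning, then $\|U\cup S\|_v\ge\kappa$ for every unit vector $v$ in a nontrivial irreducible representation of $H$.
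\end{thm}

\subsection{Adjoining a matrix coefficient}

When $c(\gamma)$ is a unit, the groups $x_\alpha$ and $x_\gamma$ are opposite root subgroups of a copy of $\SL_2$. We need a version of this fact for arbitrary $c(\gamma)$.

\begin{lem}\label{pair}
Let $B\subset R$ be finite rings containing $1/N$. Let $\gamma\in\G(R)$ and $c=c(\gamma)$. There is a congruence homomorphism $\Lambda(B)\to\G(R)$ such that, for $y\in B[t]$,
$$u^+(y)\mapsto x_\alpha(y(c)),\qquad u^-(ty)\mapsto x_\gamma(y(c)).$$
\end{lem}

\begin{proof}
Let $\mathcal O=B[\G]$ be the coordinate ring, let $\tilde\gamma\in\G(\mathcal O)$ be the generic element, and put $\tilde c=c(\tilde\gamma)$. Since $\mathcal O$ is flat over $B$, it has a finite filtration whose quotients have the form $\mathcal O/\fm\mathcal O$, with $\fm$ maximal in $B$. These quotients are domains in which $\tilde c\ne0$. So $\tilde c$ is not a zero divisor, and $\mathcal O\subset\mathcal O'=\mathcal O[1/\tilde c]$.

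Let $\mathbf P$ be the parabolic subgroup defined by the coroot of $\alpha$. It acts on $X$ by a character, and its unipotent radical $\mathbf V$ centralizes $x_\alpha$. Let $n_\alpha$ represent the reflection in $\alpha$. On a Bruhat cell, the function $\tilde c$ is nowhere zero if the Weyl element sends $\alpha$ to $-\alpha$, and vanishes otherwise. Thus the open subscheme $\{\tilde c\ne0\}$ is the big cell $\mathbf Vn_\alpha\mathbf P\cong\mathbf V\times\mathbf P$.

Write $\tilde\gamma=\nu n_\alpha\nu'$ with $\nu\in\mathbf V(\mathcal O')$ and $\nu'\in\mathbf P(\mathcal O')$. Then $x_{\tilde\gamma}(b)=\nu x_{-\alpha}(ab)\nu^{-1}$ for some unit $a$, and pairing with $X$ shows that $a=\tilde c$. Conjugating the root $\SL_2$ by $\nu$, we obtain a homomorphism $\varphi\colon\SL_2\to\G$ over $\mathcal O'$ with
$$\varphi(u^+(b))=x_\alpha(b),\qquad\varphi(u^-(\tilde cb))=x_{\tilde\gamma}(b).$$
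The homomorphism $g\mapsto\varphi(g(\tilde c))$ sends the generators in Lemma \ref{gen} into $\G(\mathcal O)$, so it sends $\Lambda(B)$ into $\G(\mathcal O)$. Compose it with the specialization $\mathcal O\to R$ at $\gamma$. This gives the required values on generators.

To check the congruence property, embed $\G$ in a special linear group. For some $M$, the entries of $\varphi(g)-1$ are polynomials in the entries of $g-1$, with no constant term and with coefficients in $\tilde c^{-M}\mathcal O$. Choose a monic $f\in B[t]$ with $f(c)=0$. If $g\equiv1\bmod t^Mf$, the entries of $\varphi(g(\tilde c))-1$ lie in $f(\tilde c)\mathcal O$, and they specialize to zero.
\end{proof}

\begin{prop}\label{adjoin}
Let $B\subset R$ be as above, and let $H<\G(R)$ contain $x_\alpha(B)$ and $\gamma$. Then $H$ contains $x_\alpha(B[c(\gamma)])$. For every vector $v$ in a representation of $H$,
$$\|x_\alpha(B[c(\gamma)])\|_v\le9\bigl(\|x_\alpha(B)\|_v+2\|\{\gamma\}\|_v\bigr).$$
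\end{prop}

\begin{proof}
The homomorphism of Lemma \ref{pair} sends $U^+$ to $x_\alpha(B)$ and $U^-$ to $\gamma x_\alpha(B)\gamma^{-1}$. Its image contains $x_\alpha(B[c(\gamma)])$. Both claims follow from Corollary \ref{nine}.
\end{proof}

\subsection{From root subgroups to the whole group}

\begin{lem}\label{count}
Let $B$ be a finite local ring containing $1/2$. Let $L$ be a Lie algebra over $B$ with basis $Y_1,\dots,Y_D$ and perfect Killing form. Suppose that each $y_j(b)=1+b\ad Y_j+\frac12b^2(\ad Y_j)^2$, $b\in B$, is an automorphism of $L$. Then
$$|y_1(B)\cdots y_D(B)|\ge\sigma|\Aut(L)|,$$
where $\sigma>0$ depends only on $D$.
\end{lem}

\begin{proof}
Let $k=B/\fm$ have $q$ elements. The Killing form of $L\otimes k$ is nondegenerate, so $\ad$ is an isomorphism from $L\otimes k$ onto its derivations. Its automorphism group is therefore a variety of dimension at most $D$ and of bounded degree, and has $O_D(q^D)$ points over $k$. An automorphism of $L$ that is trivial modulo $\fm^i$, $i\ge1$, is determined modulo $\fm^{i+1}$ by an element of $\operatorname{Der}(L\otimes k)\otimes\fm^i/\fm^{i+1}$. Hence $|\Aut(L)|=O_D(|B|^D)$.

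The map $(b_j)\mapsto y_1(b_1)\cdots y_D(b_D)$ is polynomial of degree at most $2D$. Modulo $\fm$, its differential at $0$ has rank $D$. Choose $D$ of its matrix entries to get $\Psi\colon B^D\to B^D$ whose Jacobian is a unit at $0$. Let $Z\subset k^D$ be the set where the Jacobian does not vanish. The Jacobian has degree at most $2D^2$, so $|Z|\ge\max(1,q^D-2D^2q^{D-1})\gg_Dq^D$.

By B\'ezout's theorem, $\Psi\bmod\fm$ is at most $(2D)^D$-to-one on $Z$. By Hensel's lemma, $\Psi$ is injective on the residue class of each point of $Z$. So $|\Psi(B^D)|\gg_D|B|^D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Constants depend only on $\G$ and $r$. Let $\mathcal W_n$ be the set of words of length at most $n$ in $x_\alpha(\pm1)$ and $S^{\pm1}$. For a vector $v$ in any representation of $H$, put $\eta=\|U\cup S\|_v$.

\emph{Step 1: large root subgroups.} Let $B\subset R$ be the subring generated by the elements $c(\gamma)$, $\gamma\in\mathcal W_{2D+1}$. There are boundedly many of them. Starting from the prime subring, whose image under $x_\alpha$ is $U$, we adjoin them one at a time by Proposition \ref{adjoin}. After conjugating we obtain
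\begin{equation}\label{rootgroups}
x_\gamma(B)\subset H,\qquad\|x_\gamma(B)\|_v\le C\eta\qquad(\gamma\in\mathcal W_D).
\end{equation}

\emph{Step 2: an invariant form of $\g$ over $B$.} Write $B=\prod B_i$ with $B_i$ local, and let $R=\prod R_i$ be the decomposition given by the same idempotents. Fix $i$ and a maximal ideal $\fm$ of $R_i$. The span of the $X_\gamma$, $\gamma\in\mathcal W_n$, in $\g(R_i/\fm)$ increases with $n$ until it is $H$-invariant. Since $H$ is spanning, there are $\gamma_1,\dots,\gamma_D\in\mathcal W_D$ whose vectors $Y_j=X_{\gamma_j}\in\g(R_i)$ form a basis modulo $\fm$.

We have $(X_\gamma,X_{\gamma'})=c(\gamma^{-1}\gamma')$. So the Gram matrix of the $Y_j$ has entries in $B_i$. Its determinant is nonzero modulo $\fm$, hence is a unit of the finite local ring $B_i$. It follows that the $Y_j$ form an $R_i$-basis of $\g(R_i)$, and that
$$L_i:=\bigoplus_jB_iY_j=\{Y\in\g(R_i):(Y,Y_j)\in B_i\text{ for all }j\}.$$
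The second description shows that $L_i$ contains $X_\gamma$ for all $\gamma\in\mathcal W_{D+1}$. Thus $L_i$ is $H$-invariant. By \eqref{exp} it is also preserved by $2\ad Y_j=\Ad x_{\gamma_j}(1)-\Ad x_{\gamma_j}(-1)$. So $L_i$ is a Lie algebra over $B_i$ with perfect Killing form, and
$$\Ad H\subset\prod_i\Aut(L_i).$$

\emph{Step 3: bounded generation.} Let $E$ be the product, in some order, of the groups $\Ad x_\gamma(B)$ with $\gamma\in\mathcal W_D$. Each of these groups splits according to $B=\prod B_i$. Hence $E=\prod E_i$ with $E_i\subset\Aut(L_i)$. By Lemma \ref{count}, $E_i$ has density at least $\sigma$ in $\Aut(L_i)$.

A symmetric subset of density at least $\sigma$ in a finite group, containing $1$, generates a subgroup of diameter at most $3/\sigma$. Indeed, its translates by every third point of a geodesic are disjoint. Put $H_i=\langle E_i\rangle$ and $M=\lceil3/\sigma\rceil$. Then
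$$H^0:=\prod_iH_i=(EE^{-1})^M\subset\Ad H .$$

Each $H_i$ has index at most $M$ in $\Aut(L_i)$. So $H^0$ is an intersection of subgroups of index at most $M$ in $\Ad H$. A group with $r+1$ generators has boundedly many such subgroups. Therefore $H^0$ has bounded index in $\Ad H$, and its cosets are represented by words of bounded length. Together with \eqref{rootgroups} this gives
\begin{equation}\label{adjoint}
\|H\|_v\le C_1\|U\cup S\|_v\quad\text{in every representation that factors through }\Ad H .
\end{equation}

\emph{Step 4: the centre.} We use the tensor square, as in Serre's treatment of central extensions \cite[\S1.7]{BHV}. Let $\pi$ be nontrivial and irreducible, and let $\|v\|=1$. The representation $\pi\otimes\bar\pi$ factors through $\Ad H$. If $\dim\pi\ge2$, then \eqref{basic}, \eqref{tensor} and \eqref{adjoint}, applied to $v\otimes\bar v$, give $1/\sqrt2\le2C_1\eta$.

If $\pi$ is a character, then $\pi^{z_\G}$ factors through $\Ad H$. If this power is nontrivial, \eqref{adjoint} gives $1\le C_1z_\G\eta$. Otherwise $\pi$ sends some generator to a nontrivial $z_\G$-th root of unity, and $\eta\ge1/z_\G$.
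\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R=A/\fa$ and $H=\Gamma/\Gamma(\fa)$, and let $\Z/n$ be the prime subring of $R$. We claim that $H$ is spanning, that $U\subset H$, and that
$$\|U\|_v\le C_0\|S\|_v$$
in every representation of $H$, where $C_0$ depends at most on $S_0$ or on $p$.

In case (a), $H$ contains $\G(\Z/n)$ by Theorem \ref{seed}. So it contains $U$, and it is spanning because $\G(\F_p)$ acts absolutely irreducibly on $\g(\F_p)$. The inequality follows from Theorem \ref{seed} and \eqref{basic}, applied to the restriction of the representation to $\G(\Z/n)$. In case (b), argue in the same way with the homomorphism $\SL_2(\Z/n)\to H$ attached to $\alpha$. In case (c), $U$ has order $p$ and we take $C_0=p$.

By Theorem \ref{finite}, $\|S\|_v\ge\kappa/\max(C_0,1)$ for unit vectors in nontrivial irreducible representations. This gives the lower bound for the gap.
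\end{proof}

\begin{proof}[Proof of Corollary \ref{selberg}]
Part (2) follows from case (c). In part (1), case (b) gives the gap for the group $H$ generated by the given matrices. This group contains $u^-(y_i)$ and $u^-(y_i+1)$. The elements $y_i^2$ and $(y_i+1)^2$ generate $R$, since $2$ is invertible. By Proposition \ref{adjoin}, $H$ contains $u^+(R)$. It then contains the conjugate $u^-(R)$, and so $H=\SL_2(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quadratic}]
Fix $i\ne j$ and put $n=g_i-1$, $n'=g_j-1$ and $z=nn'+n'n$. Then $z$ commutes with $n$ and $n'$, and
$$n^2=n'^2=0,\qquad nn'n=zn,\qquad n'nn'=zn' .$$
The matrices $\mathsf e$ and $t\mathsf f$ satisfy the same relations, with $t$ in place of $z$. Consequently
$$\begin{pmatrix}1+ta&b\\tc&1+td\end{pmatrix}\longmapsto1+a(z)nn'+b(z)n+c(z)n'+d(z)n'n$$
is a homomorphism on $\Lambda(\F_p)$. It is congruence because $z$ is algebraic over $\F_p$. By Corollary \ref{nine}, its image is $\langle g_i,g_j\rangle$.

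Take a nontrivial irreducible representation of $\langle g_1,\dots,g_r\rangle$. Let $Q_i=1-P_{\langle g_i\rangle}$ and $\beta=2/\sqrt p$. By Theorem \ref{angle}, the nonzero eigenvalues of $Q_i+Q_j$ are at least $1-\beta$. Equivalently, $Q_iQ_j+Q_jQ_i\ge-\beta(Q_i+Q_j)$. Summing over pairs, we see that $Q=\sum Q_i$ satisfies $Q^2\ge(1-(r-1)\beta)Q$. Since $Q$ is injective, every unit vector satisfies
$$1-(r-1)\beta\le\sum_i\|Q_iv\|^2\le\frac{p^2}4\sum_i\|g_iv-v\|^2 .\qedhere$$
\end{proof}

\subsection{Examples}

\begin{exam}\label{ex:girth}
Let $R_n=\F_p[y_1,y_2]/(y_1,y_2)^n$ with $p\ge5$ fixed. Then $\log|\SL_2(R_n)|\asymp n^2$, while every element of $\SL_2(R_n)$ has order $O(n)$. So all Cayley graphs of these groups have girth $O(\sqrt{\log|\SL_2(R_n)|})$. Nevertheless, all generating sets of bounded size that contain $u^+(1)$ give expanders.
\end{exam}

\begin{exam}
The spanning condition and the exclusion of the prime $2$ cannot simply be dropped. The matrices $u^+(1)$ and $\operatorname{diag}(y,y^{-1})$ over $\F_p[y^{\pm1}]$ generate a group with arbitrarily large cyclic congruence quotients. In characteristic $2$, the group $\SL_2(\F_2)$ is spanning and normalizes a torus. Adding an element of that torus produces arbitrarily large dihedral groups.
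\end{exam}

\begin{exam}\label{ex:cusp}
Let $\F=\F_p((1/t))$ with $p\ge5$. Take hyperbolic elements $g_1,\dots,g_r$ in Schottky position, with their discs inside the open unit disc of $\F$. This is an open condition, so their traces may be chosen algebraically independent. The group $\Gamma=u^+(\F_p[t])*\langle g_1,\dots,g_r\rangle$ is discrete and geometrically finite, with one cusp. It satisfies (ii) for the zero potential \cite[\S4.2]{Kw}.

Let $c\ne0$ be the lower left entry of $g_1$, and let $A$ be generated by $t$, $1/c$ and the entries of the $g_i$. The lower left entry of $g_1^{-1}u^+(y)g_1$ is $-c^2y$. In a finite quotient of $A$, the subring generated by $c^2$, $c^4t^2$ and $c^4(t+1)^2$ contains $t$. By Proposition \ref{adjoin}, the subgroup $\langle u^+(1),u^+(t),g_1,\dots,g_r\rangle$ satisfies (i).
\end{exam}

\section{Uniform decay of correlations and effective counting}

We keep the setting of Theorem \ref{tree}. In this section a \emph{congruence representation} is one that factors through some $\Gamma/\Gamma(\fa)$. A character is \emph{quadratic} if its square is trivial.

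Enlarge the subgroup in (i) so that its finite generating set $S$ contains $u^+(1)$, together with elements whose lower left entries generate the unit ideal. This subgroup is spanning. Indeed, wherever $c(\gamma)\ne0$, the vectors $X$, $X_\gamma$ and $\Ad(u^+(1))X_\gamma$ form a basis of $\mathfrak{sl}_2$. By Theorem \ref{main}(c) and \eqref{basic}, there is $C$ such that
\begin{equation}\label{tau}
\|v-P_\Gamma v\|\le C\|S\|_v\quad\text{in every congruence representation.}
\end{equation}

\subsection{Returns to an edge}

Fix $e_0\in\mathcal E$. The set $\Gamma^+=\{\gamma\in\Gamma:e_0\to\gamma e_0\}$ is a semigroup. The number $\ell(\gamma)$ of steps from $e_0$ to $\gamma e_0$ is additive on it.

\begin{lem}\label{semi}
The semigroup $\Gamma^+$ generates $\Gamma$ as a group. If a character $\chi$ of $\Gamma$ and a number $z\in\mathbb C$ satisfy $z^{\ell(\gamma)}\chi(\gamma)=1$ on $\Gamma^+$, then $\chi$ is quadratic and $z$ is a root of unity.
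\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ and $a\in\Gamma^+$. As $n\to\infty$, the sets of ends ahead of $\gamma a^ne_0$ shrink to one point. Infinitely many limit points lie behind $e_0$, so for large $n$ one of them also lies behind $\gamma a^ne_0$. The two edges then have a common predecessor in $\mathcal E$. By irreducibility they have one of the form $be_0$. Thus $b^{-1}$ and $b^{-1}\gamma a^n$ belong to $\Gamma^+$, and $\gamma\in\langle\Gamma^+\rangle$.

Let $\bar e_0$ be the opposite edge, and choose $b,c\in\Gamma$ with $e_0\to b\bar e_0$ and $\bar e_0\to ce_0$. Reversing $e_0\to ae_0$ gives $\bar e_0\to a^{-1}\bar e_0$ in $\ell(a)$ steps. So $bc$ and $ba^{-1}c$ lie in $\Gamma^+$, and $\ell(ba^{-1}c)=\ell(bc)+\ell(a)$. It follows that $\chi(a)^{-1}=z^{-\ell(a)}=\chi(a)$. Hence $\chi^2=1$ and $z^{2\ell(a)}=1$.
\end{proof}

\subsection{Twisted transition operators}

For a representation $\pi$ of $\Gamma$, edges $e,e'\in\mathcal E$ and $n\ge1$, put
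$$M_\pi^n(e,e')=\frac1{|\Gamma_{e'}|}\sum_{\gamma\in\Gamma}\mathsf p^{(n)}(e,\gamma e')\,\pi(\gamma),$$
where $\mathsf p^{(n)}$ is the $n$-step kernel.

\begin{prop}\label{twist}
There is $\theta<1$ such that, for every irreducible congruence representation $\pi$ other than a quadratic character,
$$\|M^n_\pi(e,e')\|\le C_{e,e'}\theta^n,$$
with $C_{e,e'}$ independent of $\pi$. For a quadratic congruence character, $M_\pi^n(e,e')$ is a periodic function of $n$ plus $O(\theta^n)$. The mean of this function is positive for the trivial character and zero for the others.
\end{prop}

\begin{proof}
We may take $e,e'$ in a set of representatives of $\Gamma\backslash\mathcal E$ that contains $e_0$. Then $M_\pi^n$ is the $n$-th power of the matrix $M^1_\pi$, and $\|M_\pi^1(e,e')\|\le\bar{\mathsf p}(e,e')$. Let
$$K_{e,e'}(z)=\sum_{n\ge1}z^n\sum_{e_1,\dots,e_{n-1}\ne e_0}M^1_\pi(e,e_1)\cdots M^1_\pi(e_{n-1},e'),\qquad K=K_{e_0,e_0}.$$
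Cutting paths at their visits to $e_0$ gives, for $|z|<1$, the renewal equation
\begin{equation}\label{renewal}
\sum_{n\ge1}z^nM_\pi^n(e,e')=K_{e,e'}(z)+K_{e,e_0}(z)\,(1-K(z))^{-1}K_{e_0,e'}(z).
\end{equation}
Each path in $K_{e,e'}$ extends, by a fixed prefix and a fixed suffix, to a first return to $e_0$. By the WSG property, all the $K_{e,e'}$ are therefore holomorphic on one disc of radius greater than $1$. They are bounded there independently of $\pi$. Moreover
$$K(z)=\sum_{\gamma\in\Gamma^+}\mu(\gamma)z^{\ell(\gamma)}\pi(\gamma),$$
where $\mu$ is a probability measure independent of $\pi$. Its support consists of the $\gamma\in\Gamma^+$ for which the path $e_0\to\gamma e_0$ has no intermediate edge in $\Gamma e_0$. This support generates the semigroup $\Gamma^+$.

We claim that $\|(1-K(z))^{-1}\|$ is bounded, uniformly for $|z|\le1$ and for $\pi$ as in the first assertion. Otherwise there are such $\pi_j$, points $z_j\to z$ of the closed unit disc, and unit vectors $v_j$ with $K(z_j)v_j-v_j\to0$. Taking inner products with $v_j$, we find that
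$$z_j^{\ell(\gamma)}\pi_j(\gamma)v_j-v_j\to0$$
for each $\gamma$ in the support of $\mu$. In particular $|z|=1$. By Lemma \ref{semi}, for every $\gamma\in\Gamma$ there is a scalar $\chi(\gamma)$ with $\pi_j(\gamma)v_j-\chi(\gamma)v_j\to0$. The function $\chi$ is a character equal to $z^{-\ell}$ on $\Gamma^+$, so it is quadratic.

Now $\|S\|_{v_j\otimes\bar v_j}\to0$. By \eqref{tau} and \eqref{tensor}, $\pi_j$ is a character for large $j$, and then $\pi_j\to\chi$ pointwise. Applying \eqref{tau} to $\pi_j\bar\pi_{j'}$ shows that the sequence is eventually constant. So $\pi_j=\chi$ for large $j$, a contradiction. This proves the claim.

The derivative $K'$ is bounded near the closed unit disc, uniformly in $\pi$. So the claim persists on a disc $|z|\le1/\theta$ with $\theta<1$. Cauchy's estimates, applied to \eqref{renewal}, give the first assertion.

By (i) there are finitely many quadratic congruence characters. For such a $\pi$, a zero $z$ of $1-K$ in the closed unit disc satisfies $z^\ell\pi=1$ on $\Gamma^+$. It is therefore a root of unity, and it is simple because $zK'(z)=\sum\mu(\gamma)\ell(\gamma)>0$. Subtracting the finitely many poles from \eqref{renewal}, and increasing $\theta$ if necessary, gives the second assertion. The point $z=1$ is a zero only for trivial $\pi$. In that case the mean is $K_{e,e_0}(1)K_{e_0,e'}(1)/K'(1)>0$.
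\end{proof}

\subsection{Mixing and counting}

\begin{proof}[Proof of Theorem \ref{tree}]
Put $\bar\Gamma=\Gamma/\Gamma(\fa)$.

(1) Averaging over $\Gamma_\fa/\Gamma(\fa)$ is an orthogonal projection that commutes with $\phi$. We may therefore assume that $f_2$ also has average zero. Let $\pi$ be the left regular representation on the functions on $\bar\Gamma$ that sum to zero over each coset of $\Gamma_\fa/\Gamma(\fa)$. It contains no quadratic character. The formula $\mathbf f_i(\xi)(g)=f_i(g^{-1}\xi)$ defines $\Gamma$-equivariant maps from $S\T$ to this space. The integral to be estimated equals $\int_{\Gamma\backslash S\T}\langle\mathbf f_1\circ\phi^n,\mathbf f_2\rangle\,dm$.

Consider the cylinders of positive measure that prescribe $\xi|_{[-s,s]}$, with $\xi(0)\in\Gamma V_0$. Let $\mathcal C$ be a finite set of representatives of their $\Gamma$-orbits. The maps $\mathbf f_i$ are constant on each $Z\in\mathcal C$, and $\|\mathbf f_i(Z)\|\le C\|f_i\|_2$ with $C$ independent of $\fa$. Unfolding the integral gives
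$$\sum_{Z,Z'\in\mathcal C}\frac1{|\Gamma_Z||\Gamma_{Z'}|}\sum_{\gamma\in\Gamma}m(Z\cap\phi^{-n}\gamma Z')\,\langle\pi(\gamma)\mathbf f_1(Z'),\mathbf f_2(Z)\rangle .$$
Let $e$ be the last edge of $Z$ and $e'$ the first edge of $Z'$. For $n\ge2s$, the Markov property gives
$$m(Z\cap\phi^{-n}\gamma Z')=C_{Z,Z'}\,\mathsf p^{(n-2s+1)}(e,\gamma e').$$
The bound now follows from Proposition \ref{twist}, applied to each irreducible constituent of $\pi$. For $n<2s$, use the Cauchy--Schwarz inequality.

(2) Sort the segments from $x$ to $\gamma x$ by their first edge $e$ and their last edge $\gamma e'$. For $n\ge2$, formula \eqref{chain} gives
$$\sum_{d(x,\gamma x)=n}e^{\int_x^{\gamma x}\widetilde F}\pi(\gamma)=e^{\delta(n-1)}\sum_{e,e'}e^{\widetilde F(e)}\frac{h(e)}{h(e')}\,|\Gamma_{e'}|\,M_\pi^{n-1}(e,e').$$
Here $e\in\mathcal E$ starts at $x$ and $e'\in\mathcal E$ ends at $x$, so the sum is finite. Combine this with the inversion formula
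$$\mathbf 1_{g\Gamma(\fa)}(\gamma)=\frac1{|\bar\Gamma|}\sum_\pi\dim\pi\cdot\operatorname{tr}\pi(g^{-1}\gamma),$$
where $\pi$ runs over the irreducible representations of $\bar\Gamma$. The quadratic characters of $\bar\Gamma$ are exactly the characters of $\Gamma/\Gamma_\fa$. By Proposition \ref{twist} they contribute $c(n)e^{\delta n}/|\bar\Gamma|+O(\theta^ne^{\delta n})$, with $c$ as stated. The other representations contribute at most
$$\frac1{|\bar\Gamma|}\sum_\pi(\dim\pi)^2\,C\theta^ne^{\delta n}\le C\theta^ne^{\delta n}.\qedhere$$
\end{proof}

\begin{thebibliography}{MVW}
\small
\bibitem[BB]{BB} O. Becker and E. Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008).
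\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Generalization of Selberg's $3/16$ theorem and affine sieve}, Acta Math. 207 (2011).
\bibitem[BV]{BV} J. Bourgain and P. Varj\'u, \emph{Expansion in $\SL_d(\Z/q\Z)$, $q$ arbitrary}, Invent. Math. 188 (2012).
\bibitem[Bra]{Bra} H. Bradford, \emph{Expansion, random walks and sieving in $\SL_2(\F_p[t])$}, arXiv:1501.03199.
\bibitem[Bre]{Bre} E. Breuillard, \emph{Diophantine geometry and uniform growth of finite and infinite groups}, Proc. ICM, 2014.
\bibitem[BrG]{BrG} E. Breuillard and A. Gamburd, \emph{Strong uniform expansion in $\SL(2,p)$}, Geom. Funct. Anal. 20 (2010).
\bibitem[BPP]{BPP} A. Broise-Alamichel, J. Parkkonen and F. Paulin, \emph{Equidistribution and counting under equilibrium states in negative curvature and trees}, Progr. Math. 329, Birkh\"auser, 2019.
\bibitem[Bu]{Bu} M. Burger, \emph{Kazhdan constants for $\SL(3,\Z)$}, J. Reine Angew. Math. 413 (1991).
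\bibitem[Dr]{Dr} V. Drinfeld, \emph{The proof of Petersson's conjecture for $\mathrm{GL}(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988).
\bibitem[DJ]{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).
\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).
\bibitem[EJK]{EJK} M. Ershov, A. Jaikin-Zapirain and M. Kassabov, \emph{Property (T) for groups graded by root systems}, Mem. Amer. Math. Soc. 249 (2017).
\bibitem[GHS]{GHS} M. Garonzi, Z. Halasi and G. Somlai, \emph{On the diameter of Cayley graphs of classical groups with generating sets containing a transvection}, arXiv preprint, 2022.
\bibitem[HS]{HS} W. He and N. de Saxc\'e, \emph{Linear random walks on the torus}, Duke Math. J. 171 (2022).
\bibitem[KN]{KN} M. Kassabov and N. Nikolov, \emph{Universal lattices and property tau}, Invent. Math. 165 (2006).
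\bibitem[Kw]{Kw} S. Kwon, \emph{Effective mixing and counting in Bruhat--Tits trees}, arXiv:1506.04306.
\bibitem[LS]{LS} B. Longo and A. Salehi Golsefidy, \emph{Towards super-approximation in positive characteristic}, arXiv:1908.07014.
\bibitem[Lu1]{Lu1} A. Lubotzky, \emph{Finite simple groups of Lie type as expanders}, J. Eur. Math. Soc. 13 (2011).
\bibitem[Lu2]{Lu2} A. Lubotzky, \emph{Expander graphs in pure and applied mathematics}, Bull. Amer. Math. Soc. 49 (2012).
\bibitem[LSh]{LSh} A. Lubotzky and Y. Shomroni, \emph{Expansion in powers of simple groups of Lie type}, arXiv:2611.21492.
\bibitem[MVW]{MVW} C. Matthews, L. Vaserstein and B. Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. 48 (1984).
\bibitem[MO]{MO} A. Mohammadi and H. Oh, \emph{Matrix coefficients, counting and primes for orbits of geometrically finite groups}, J. Eur. Math. Soc. 17 (2015).
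\bibitem[Mo1]{Mo1} M. Morgenstern, \emph{Ramanujan diagrams}, SIAM J. Discrete Math. 7 (1994).
\bibitem[Mo2]{Mo2} M. Morgenstern, \emph{Natural bounded concentrators}, Combinatorica 15 (1995).
\bibitem[OW]{OW} H. Oh and D. Winter, \emph{Uniform exponential mixing and resonance free regions for convex cocompact congruence subgroups of $\SL_2(\Z)$}, J. Amer. Math. Soc. 29 (2016).
\bibitem[SV]{SV} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012).
\bibitem[Sa]{Sa} P. Sarkar, \emph{Generalization of Selberg's $3/16$ theorem for geometrically finite thin subgroups of $\mathrm{SO}(n,1)$}, arXiv:2606.18674.
\bibitem[Se]{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).
\bibitem[Sh]{Sh} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES 90 (1999).
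\bibitem[SS]{SS} T. Springer and R. Steinberg, \emph{Conjugacy classes}, in Lecture Notes in Math. 131, Springer, 1970.
\bibitem[St]{St} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.
\end{thebibliography}

\end{document}
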